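\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\hh}[1]{\operatorname{H}(#1)}
\newcommand{\HH}[2]{\operatorname{H}_{#1}(#2)}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\height}{\operatorname{height}}
\newcommand{\supheight}{\operatorname{super\,height}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Image}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
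\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{rankinequality}{Exponential Rank Inequality}
\newtheorem*{homologyinequality}{Homology Inequality}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}

\theoremstyle{remark}
\newtheorem{step}{Step}

\numberwithin{equation}{theorem}

\begin{document}

\title[Exponential rank inequalities]
{Exponential rank inequalities\\ for differential modules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over any commutative noetherian ring of prime characteristic $p$, a
differential module with a finite free flag and non-zero homology of
codimension $d$ has rank at least $\frac12p^{d/(p-1)}$. The factor $\frac12$
can be dropped for complexes, and also when $p=2$. This replaces the linear
bound of Avramov, Buchweitz, and Iyengar by an exponential one. It proves
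their conjectured bound $2^d$ for all local rings of characteristic $2$,
extending VandeBogert's theorem for regular rings. It also answers a question
of Iyengar and Walker for each fixed positive residual characteristic. The
same method bounds the homology of perfect complexes over modular group
algebras.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

How small can a complex of free modules be if its homology has codimension
$d$? Algebraists ask this about free resolutions, and topologists about
algebraic models of spaces with free group actions. In both subjects the
benchmark is the Koszul complex, whose total rank is $2^d$.

Avramov, Buchweitz, and Iyengar \cite{ABI} found a setting that covers both
problems. A \emph{differential module} over a commutative noetherian ring $R$
is an $R$-module $F$ with an endomorphism $\delta$ satisfying $\delta^2=0$; its
homology is $\hh F=\Ker\delta/\Image\delta$. It has a \emph{finite free flag}
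if it has a finite basis in which the matrix of $\delta$ is strictly upper
triangular. Assume that this is so and that $\hh F\ne0$, and let $d$ be the
height of $\Ann_R\hh F$. For algebras over a field two inequalities are proved
in \cite{ABI}. The Class Inequality says that a flag in $F$ has at least
$d+1$ steps. It is sharp, and by Andr\'e's construction of big Cohen--Macaulay
algebras \cite{An} its proof now applies to all noetherian rings. The Rank
Inequality reads
\[
\rank_RF\ge2d\,.
\]
Conjecture 5.3 of \cite{ABI} predicts the much larger bound $2^d$.

For free resolutions the bound $2^d$ has been established over large classes
of rings, by Walker \cite{Wa} and by VandeBogert and Walker \cite{VW}. For
arbitrary complexes it is false: Iyengar and Walker \cite{IW} gave
counterexamples over regular local rings of dimension at least $8$ and residual
characteristic different from $2$. They asked whether, over regular local
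rings, there is still a bound $a^d$ with $a>1$. Recently VandeBogert \cite{Va}
proved the conjecture of \cite{ABI} over \emph{regular} rings of characteristic
$2$. Over singular rings of characteristic $2$, and even over regular rings of
odd characteristic, the bounds for arbitrary flags that we know of in the
literature are linear in $d$.

Our main result is an exponential bound over every ring of prime
characteristic.

\begin{rankinequality}
Let $R$ be a commutative noetherian ring of prime characteristic $p$, and let
$F$ be a differential $R$-module with a finite free flag and $\hh F\ne0$. For
$d=\height\Ann_R\hh F$ there are inequalities
\[
\rank_RF\ge
\begin{cases}
2^d&\text{when $p=2$;}\\
p^{d/(p-1)}&\text{when $F$ and its flag are $\BZ/2$-graded;}\\
\frac12\,p^{d/(p-1)}&\text{in all cases.}
\end{cases}
\]
\end{rankinequality}

The first line is sharp, and settles the conjecture of \cite{ABI} for all rings
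of characteristic $2$. The second covers finite free complexes; in
characteristic $3$, for instance, their total rank is at least $(\sqrt3)^d$.
As in \cite{ABI}, height may be replaced by super height, and $\hh F$ by the
homology of any retract of $F$. For local rings of mixed characteristic and
homology of finite length the inequalities hold with $d-1$ in place of $d$.
Thus the question of Iyengar and Walker has a positive answer, with no
regularity hypothesis, once a positive residual characteristic is fixed.

The base $p^{1/(p-1)}$ tends to $1$ as $p$ grows. We therefore obtain nothing
for algebras over $\BQ$, and we do not decide whether one base works for all
primes.

The proof starts from the strategy of \cite{Va}, which compares
$F\otimes_RF$ with its Tate construction for the group of order $2$. There the
homology of the Tate construction is computed exactly, using the flatness of
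Frobenius over a regular ring. We replace that computation by an asymptotic
argument. The group $(\BZ/p)^e$ permutes the factors of $F^{\otimes p^e}$, and
we form the Tate construction along a generic shifted cyclic subgroup. Let
$(R,\fm)$ be local and let $\hh F$ have finite length. The length of the
resulting homology increases by a factor of at most $(\rank_RF)^{p-1}$ from
$e-1$ to $e$, although the number of tensor factors is multiplied by $p$. On
the other hand, it is at least a constant multiple of the length of
$R/\fm^{p^e}$. Letting $e$ grow gives the theorem.

The same mechanism works over group algebras.

\begin{homologyinequality}
Let $k$ be a field of characteristic $p$ and $G$ a finite group containing
$(\BZ/p)^r$. Each bounded complex $C$ of projective $kG$-modules with
$\hh C\ne0$ satisfies
\[
\sum_n\rank_k\HH nC\ge p^{r/(p-1)}\,.
\]
\end{homologyinequality}

For $p=2$ this is due to VandeBogert \cite{Va}. For the chain complex of a
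finite simplicial set with a free action of $(\BZ/p)^r$, the inequality, with
the same constant, is announced in \cite[\S1]{Va} as joint work of VandeBogert
and Walker, with a topological proof. What is new here is the case of arbitrary
complexes at odd primes, and its consequence for actions that are not free.

Sections \ref{sec:dm}--\ref{sec:powers} contain the tools. The Exponential Rank
Inequality is proved for local rings in Section \ref{sec:local} and in general
in Section \ref{sec:global}. Group algebras are treated in Section
\ref{sec:groups}. In Section \ref{sec:matrices} the main theorem is recast as a
logarithmic bound on the heights of certain ideals of minors.

\section{Differential modules}
\label{sec:dm}

Throughout, $R$ is a commutative noetherian ring and $p$ is a prime number.
This section fixes terminology, which mostly comes from
\cite[\S\S1--2]{ABI}, and records a semicontinuity property of homology.

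\begin{chunk}\textit{Flags and retracts.}
A morphism of differential modules is a linear map commuting with $\delta$. We
call $D$ a \emph{retract} of $F$ if there are morphisms $D\to F\to D$ whose
composition is the identity. A \emph{finite free flag} in $F$ is a chain of
submodules
\[
0=F^{-1}\subseteq F^0\subseteq\cdots\subseteq F^l=F
\]
such that each $F^n/F^{n-1}$ is free of finite rank and
$\delta(F^n)\subseteq F^{n-1}$.
\end{chunk}

\begin{chunk}\textit{Gradings.}
\label{gradings}
A differential module is \emph{graded} if it is given as the direct sum of an
even and an odd part, and $\delta$ maps each part to the other. Morphisms and
retractions of graded differential modules are required to preserve parity. A
flag is \emph{graded} if it consists of graded submodules.

The direct sum of the terms of a finite free complex is a graded differential
module with a graded finite free flag. So is a semifree DG module of finite
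rank over a polynomial ring on variables of even degree.

To any differential module $D$ one associates the graded differential module
\[
\widetilde D=D\oplus D\quad\text{with}\quad\delta(x,y)=(\delta y,\delta x)\,.
\]
This construction is functorial, takes finite free flags to graded ones,
doubles ranks, and satisfies $\hh{\widetilde D}\cong\hh D\oplus\hh D$.
\end{chunk}

\begin{chunk}\textit{Length of homology.}
\label{length}
Set $h_R(D)=\length_R\hh D$; this may be infinite. An exact sequence
$0\to D'\to D\to D''\to0$ of differential modules induces an exact triangle in
homology; see \cite[1.2]{ABI}. Consequently
\[
h_R(D)\le h_R(D')+h_R(D'')\,,
\]
and $\hh{D'}\to\hh D$ is bijective if $\hh{D''}=0$.

For a local ring $(R,\fm,k)$, let $R(t)$ be the localization of the polynomial
ring $R[t]$ at $\fm R[t]$. It is flat over $R$ and its maximal ideal is
$\fm R(t)$, so the functor $R(t)\otimes_R-$ preserves lengths.
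\end{chunk}

The next lemma is a general form of \cite[Proposition 2.5]{Va}, which is proved
there by means of multiplicities.

\begin{lemma}
\label{specialization}
Let $(R,\fm,k)$ be a local ring and $M$ a finitely generated differential
$R[t]$-module on which $t$ is a non-zero-divisor. Then
\[
h_{R(t)}(R(t)\otimes_{R[t]}M)\le h_R(M/tM)\,.
\]
\end{lemma}

\begin{proof}
Set $H=\hh M$ and $\fp=\fm R[t]$; the left-hand side is the length of $H_\fp$.
The exact sequence $0\to M\xrightarrow{t}M\to M/tM\to0$ embeds $H/tH$ into
$\hh{M/tM}$. It thus suffices to show that if $H_\fp$ has length at least $n$,
then so does $H/tH$.

As $H_\fp$ is noetherian, it contains a chain
$H_\fp=L^0\supset L^1\supset\cdots\supset L^n$ with $L^{i-1}/L^i\cong k(t)$.
Let $H^i$ be the preimage of $L^i$ in $H$, so that $(H^i)_\fp=L^i$. Each
$H^{i-1}/H^i$ is a non-zero finitely generated $R[t]$-submodule of $k(t)$, and
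hence is isomorphic to $k[t]$. Since $t$ is a non-zero-divisor on $k[t]$, the
$R$-module $H/(H^n+tH)$ has length $n$. It is a quotient of $H/tH$.
\end{proof}

\section{Tate modules}
\label{sec:tate}

In this section $(R,\fm,k)$ is a local ring of characteristic $p$. We attach
numerical invariants to differential modules with an action of an elementary
abelian $p$-group. Gradings play no role here.

\begin{chunk}\textit{Generic elements.}
For $e\ge0$ let $E_e$ be the elementary abelian $p$-group with basis
$\sigma_1,\dots,\sigma_e$, written multiplicatively; thus
$1=E_0\subset E_1\subset\cdots$. Define local rings by $R_0=R$ and
$R_e=R_{e-1}(t_e)$. The ring $R_e$ is the localization of $R[t_1,\dots,t_e]$ at
the prime ideal generated by $\fm$, so it contains the field
$K_e=\BF_p(t_1,\dots,t_e)$. In the group algebra $K_eE_e$ set
\[
z_e=t_1(\sigma_1-1)+\cdots+t_e(\sigma_e-1)\,.
\]
Note that $z_0=0$, and that $z_e^p=0$ for every $e$.
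\end{chunk}

\begin{chunk}\textit{Tate modules.}
\label{tate}
Let $W$ be a finitely generated differential $RE_e$-module. Let $\sT_e(W)$ be
the $R_e$-module $(R_e\otimes_RW)^{\oplus2}$ with the endomorphism
\begin{equation}
\label{tate:formula}
\partial(a,b)=(\delta a+z_eb\,,\ z_e^{p-1}a-\delta b)\,.
\end{equation}
Since $z_e$ commutes with $\delta$ and $z_e^p=0$, one has $\partial^2=0$. Set
\[
\tau_e(W)=\tfrac12\,h_{R_e}(\sT_e(W))\,.
\]
The functor $\sT_e$ is exact, so \ref{length} gives the following properties.
\begin{enumerate}[\rm(1)]
\item
$\tau_e$ is additive on direct sums.
\item
If $W$ has a finite filtration by differential $RE_e$-submodules with
subquotients $W_i$, then $\tau_e(W)\le\sum_i\tau_e(W_i)$.
\item
If $E_e$ acts trivially on $W$, then
$\hh{\sT_e(W)}\cong(R_e\otimes_R\hh W)^{\oplus2}$ naturally in $W$, and
$\tau_e(W)=h_R(W)$. In particular, $\tau_0=h_R$.
\end{enumerate}
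\end{chunk}

\begin{theorem}
\label{smith}
Let $W$ be a finitely generated differential $RE_e$-module.
\begin{enumerate}[\rm(1)]
\item
Restriction to subgroups yields inequalities
\[
\tau_e(W)\le\tau_{e-1}(W)\le\cdots\le\tau_0(W)=h_R(W)\,.
\]
\item
Suppose $W=\bigoplus_{s\in\Omega}W_s$ as differential $R$-modules, where
$\Omega$ is a finite $E_e$-set and $\sigma W_s=W_{\sigma s}$ for all
$\sigma\in E_e$ and $s\in\Omega$. Then
\[
\tau_e(W)=\sum_{s\in\Omega^{E_e}}\tau_e(W_s)\,,
\]
where $\Omega^{E_e}$ is the set of fixed points.
\end{enumerate}
\end{theorem}

\begin{remark}
One may think of $\tau_e(W)$ as the total Betti number of a fixed point set.
Part (1) then corresponds to the Smith--Floyd inequality \cite{Fl}, and part (2)
to the localization theorem. The unit $1+z_e$ generates a shifted cyclic
subgroup in the sense of Dade \cite{Da} and Carlson \cite{Cn}; generic ones
were used by Benson, Carlson, and Rickard \cite{BCR}. The freeness argument in
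the proof of (2) is standard in that theory.
\end{remark}

\begin{proof}[Proof of Theorem \ref{smith}]
(1) It suffices to prove the first inequality, for $e\ge1$. The element
$z=z_{e-1}+t_e(\sigma_e-1)$ lies in $R_{e-1}[t_e]E_e$, so formula
\eqref{tate:formula} makes
\[
M=(R_{e-1}[t_e]\otimes_RW)^{\oplus2}
\]
a finitely generated differential $R_{e-1}[t_e]$-module. The variable $t_e$ is
a non-zero-divisor on $M$, and one has
\[
M/t_eM=\sT_{e-1}(W)\quad\text{and}\quad
R_e\otimes_{R_{e-1}[t_e]}M=\sT_e(W)\,.
\]
Now apply Lemma \ref{specialization} to the local ring $R_{e-1}$.

(2) Write $E$, $K$, $z$ for $E_e$, $K_e$, $z_e$. By additivity we may assume
that $\Omega$ is a single orbit with more than one element, and must show
$\tau_e(W)=0$. In this case $W$ is induced from a proper subgroup of $E$.
Inducing in stages, we get $W\cong RE\otimes_{RH}V$ for a subgroup $H$ of index
$p$ and a differential $RH$-module $V$.

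Let $\gamma$ generate $E/H$, and let $\gamma^{c_i}$ be the image of $\sigma_i$,
with $c_i\in\BF_p$. The image of $z$ in $K[E/H]$ is congruent to
$(\sum_ic_it_i)(\gamma-1)$ modulo $(\gamma-1)^2$. Some $c_i$ is non-zero, so
$\sum_ic_it_i\ne0$ in $K$. Therefore $1,z,\dots,z^{p-1}$ map to a $K$-basis of
$K[E/H]=K\otimes_{KH}KE$. As $KE$ is free over the local ring $KH$, these
elements form a basis of $KE$ over $KH$, and hence one of $R_eE$ over $R_eH$.
This gives a decomposition of differential $R_e$-modules
\[
R_e\otimes_RW=\bigoplus_{i=0}^{p-1}z^i\otimes(R_e\otimes_RV)\,.
\]
Define an endomorphism $\nu$ by $\nu(1\otimes v)=0$ and
$\nu(z^i\otimes v)=z^{i-1}\otimes v$ for $1\le i\le p-1$. It commutes with
$\delta$ and satisfies
\[
z\nu+\nu^{p-1}z^{p-1}=\id=\nu z+z^{p-1}\nu^{p-1}\,.
\]
For the endomorphism $\chi(a,b)=(\nu^{p-1}b,\nu a)$ of $\sT_e(W)$ one gets
\begin{align*}
\partial\chi(a,b)&=(\delta\nu^{p-1}b+z\nu a\,,\ z^{p-1}\nu^{p-1}b-\delta\nu a)\,,\\
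\chi\partial(a,b)&=(\nu^{p-1}z^{p-1}a-\nu^{p-1}\delta b\,,\ \nu\delta a+\nu zb)\,.
\end{align*}
Thus $\partial\chi+\chi\partial=\id$, and $\hh{\sT_e(W)}=0$.
\end{proof}

\section{Tensor powers}
\label{sec:powers}

We keep the local ring $(R,\fm,k)$ of characteristic $p$; unadorned tensor
products are taken over $R$. We also fix a finite group $G$. It is needed only
in Section \ref{sec:groups}, and for the Exponential Rank Inequality one may
take $G=1$.

\begin{chunk}\textit{Tensor products.}
When $p$ is odd, let $\sD(R)$ be the category of graded differential
$R$-modules that are finite free over $R$. It is symmetric monoidal, with
\[
\delta(x\otimes y)=\delta x\otimes y+(-1)^{|x|}x\otimes\delta y
\]
and with symmetry $x\otimes y\mapsto(-1)^{|x||y|}y\otimes x$. The module
$\Hom_R(X,Y)$ is an object of $\sD(R)$, with
$\delta(\varphi)=\delta\varphi-(-1)^{|\varphi|}\varphi\delta$. Setting
$X^*=\Hom_R(X,R)$, one has an isomorphism $Y\otimes X^*\cong\Hom_R(X,Y)$.

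When $p=2$ the signs disappear and these constructions need no grading. In that
case $\sD(R)$ denotes the category of all differential $R$-modules that are
finite free over $R$, and references to parity are to be ignored.

Let $\sD(R,G)$ be the category of objects of $\sD(R)$ with an action of $G$.
The group acts diagonally on tensor products. A \emph{line} is an object of
rank one over $R$, of either parity, with $\delta=0$ and trivial action of $G$.
We write $X_G=R\otimes_{RG}X$. We use the standard fact that $X\otimes Y$ is
projective over $RG$ if $X$ is projective over $RG$ and $Y$ is free over $R$.
\end{chunk}

\begin{chunk}\textit{Powers.}
For $X$ in $\sD(R,G)$ set
\[
\sP_e(X)=\bigotimes_{\sigma\in E_e}X\,.
\]
The group $E_e$ acts on the index set by translation, and hence on $\sP_e(X)$
through the symmetry. This action commutes with that of $G$, so $\sP_e$ is a
functor from $\sD(R,G)$ to $\sD(R,G\times E_e)$. Regrouping factors gives
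isomorphisms
\begin{alignat}{2}
\label{power:product}
\sP_e(X\otimes Y)&\cong\sP_e(X)\otimes\sP_e(Y)
&&\qquad\text{in }\sD(R,G\times E_e)\,,\\
\label{power:restriction}
\sP_e(X)&\cong\sP_{e-1}(X^{\otimes p})
&&\qquad\text{in }\sD(R,G\times E_{e-1})\,.
\end{alignat}
The second one, for $e\ge1$, comes from
$E_e=E_{e-1}\times\langle\sigma_e\rangle$.
\end{chunk}

\begin{chunk}\textit{The invariants $\mu_e$.}
\label{mu}
For $D$ in $\sD(R,G)$ set
\[
\mu_e(D)=\tau_e\big(\sP_e(D)_G\big)\,.
\]
These numbers have the following properties.
\begin{enumerate}[\rm(1)]
\item
$\mu_0(D)=h_R(D_G)$.
\item
If $D'$ is a retract of $D$, then $\mu_e(D')\le\mu_e(D)$.
\item
If $L$ is a line, then $\mu_e(D\otimes L)=\mu_e(D)$.
\item
$\mu_e(D)\le\mu_{e-1}(D^{\otimes p})$ for $e\ge1$.
\end{enumerate}

Property (1) is \ref{tate}(3), and (2) holds because functors preserve
retracts. For (3), observe that $\sP_e(L)$ has rank one and $\delta=0$. Each
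element of $E_e$ acts on it by a sign whose $p$th power is $1$, and such a sign
equals $1$ in $R$. So \eqref{power:product} shows that $\sP_e(D\otimes L)$ and
$\sP_e(D)$ are isomorphic once gradings are forgotten. Property (4) follows
from Theorem \ref{smith}(1) and \eqref{power:restriction}.
\end{chunk}

Although $\sP_e$ is not additive for $e\ge1$, the invariant $\mu_e$ is
subadditive. For $e=1$ this reflects the familiar exactness of the Tate
construction on $p$th powers; see \cite[Proposition III.1.1]{NS} and
\cite[Lemma 2.3]{Va}.

\begin{proposition}
\label{subadditive}
Let $D$ and $X$ be objects of $\sD(R,G)$, with $D$ projective over $RG$. If
$0=X^0\subseteq X^1\subseteq\cdots\subseteq X^n=X$ is a filtration in
$\sD(R,G)$ whose subquotients $X_i=X^i/X^{i-1}$ are free over $R$, then
\[
\mu_e(D\otimes X)\le\sum_{i=1}^n\mu_e(D\otimes X_i)\,.
\]
\end{proposition}

\begin{proof}
For each function $f\colon E_e\to\{1,\dots,n\}$ set
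\[
|f|=\sum_{\sigma\in E_e}f(\sigma)\,,\qquad
X^f=\bigotimes_{\sigma\in E_e}X^{f(\sigma)}\,,\qquad
X_f=\bigotimes_{\sigma\in E_e}X_{f(\sigma)}\,.
\]
The filtration of $X$ splits over $R$. Hence each $X^f$ is a submodule of
$\sP_e(X)$, and the submodules $Y^j=\sum_{|f|\le j}X^f$ form a finite
filtration of $\sP_e(X)$, stable under $\delta$ and $G\times E_e$, with
canonical isomorphisms
\[
Y^j/Y^{j-1}\cong\bigoplus_{|f|=j}X_f
\]
of differential $RG$-modules. The group $E_e$ permutes the summands on the
right as it permutes the functions $f$.

Each $\sP_e(D)\otimes X_f$ is projective over $RG$, so the filtration
$\sP_e(D)\otimes Y^j$ splits over $RG$. Applying $(-)_G$ and using
\eqref{power:product}, we obtain a filtration of $\sP_e(D\otimes X)_G$ by
differential $RE_e$-submodules. The direct sum of its subquotients is
\[
W=\bigoplus_f\big(\sP_e(D)\otimes X_f\big)_G\,.
\]
Thus $\mu_e(D\otimes X)\le\tau_e(W)$, by \ref{tate}(1) and \ref{tate}(2). The
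functions fixed by $E_e$ are the constant ones, and the summand of $W$ indexed
by the constant $i$ is $\sP_e(D\otimes X_i)_G$. Theorem \ref{smith}(2) now gives
$\tau_e(W)=\sum_i\mu_e(D\otimes X_i)$.
\end{proof}

\section{Rank inequality. I}
\label{sec:local}

In this section $(R,\fm,k)$ is a local ring of characteristic $p$, and $G=1$.
The following theorem is the core of the paper. Its proof closes the section.

\begin{theorem}
\label{local}
Let $F$ be a differential $R$-module with a finite free flag, and $D$ a retract
of $F$ with $0<h_R(D)<\infty$. If $p$ is odd, assume that $F$, its flag, and
the retraction are graded. For every $e\ge0$ one then has
\begin{equation}
\label{local:estimate}
\length_R(R/\fm^{p^e})\le(\rank_RF)^{(p-1)e+1}\,h_R(D)\,.
\end{equation}
As a consequence, there is an inequality
\[
(\rank_RF)^{p-1}\ge p^{\dim R}\,.
\]
\end{theorem}

\begin{remark}
The idea of bounding ranks through the inequality
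$h_R(F\otimes F)\le\rank_RF\cdot h_R(F)$ is Walker's \cite{Wa}. He estimates the
left-hand side by Euler characteristics, using Adams operations, and reaches
singular rings of odd characteristic through limits over the iterates of
Frobenius. Euler characteristics may vanish when homology occurs in both
parities. VandeBogert \cite[Theorem 2.8]{Va} avoids them. In our notation, for
$R$ regular and $p=2$ he proves
\[
2^{\dim R}\,h_R(F)=\mu_1(F)\le h_R(F\otimes F)\le\rank_RF\cdot h_R(F)\,.
\]
The two inequalities are the case $p=2$, $e=1$ of Step \ref{step:upper} below.
The equality is where regularity is used. The next proposition is our
substitute for it.
\end{remark}

\begin{proposition}
\label{lower}
Let $A$ be an object of $\sD(R)$. If $A$ contains an even cycle $a$ whose class
in $\hh{A/\fm A}$ is not zero, then for every $e\ge0$ one has
\[
\mu_e(A)\ge\length_R(R/\fm^{p^e})\,.
\]
\end{proposition}

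\begin{proof}
Set $E=E_e$ and $q=p^e$. By hypothesis, there is an even linear form on
$A/\fm A$ that vanishes on boundaries and takes the value $1$ on the image of
$a$. Lift it to an even linear form $\lambda\colon A\to R$, and rescale by a
unit to get $\lambda(a)=1$. Then $\lambda\delta(A)\subseteq\fm$, so for
$B=\Ker\lambda$ one has
\[
A=Ra\oplus B\,,\qquad\delta(a)=0\,,\qquad\delta(B)\subseteq\fm a\oplus B\,.
\]

For a subset $S\subseteq E$, let $A_S\subseteq\sP_e(A)$ be the tensor product
with factors $Ra$ in the positions belonging to $S$, and $B$ in the others.
Then $\sP_e(A)=\bigoplus_SA_S$ as $R$-modules, $\sigma A_S=A_{\sigma S}$ for
$\sigma\in E$, and
\begin{equation}
\label{lower:differential}
\delta(A_S)\subseteq A_S+\sum_{\sigma\notin S}\fm A_{S\cup\{\sigma\}}\,.
\end{equation}
It follows that $U=\bigoplus_S\fm^{|S|}A_S$ is a differential $RE$-submodule of
$\sP_e(A)$. Set
\[
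Q=\sP_e(A)/U\,,\qquad Q_S=A_S/\fm^{|S|}A_S\,,\qquad
Q^j=\bigoplus_{|S|\ge j}Q_S\,.
\]
By \eqref{lower:differential}, each $Q^j$ is a differential $RE$-submodule of
$Q$. One has $Q^1=Q$, because $Q_\varnothing=0$. The module $Q^q=Q_E$ is
isomorphic to $R/\fm^q$; it is generated by the image of $a^{\otimes q}$, which
is a cycle fixed by $E$.

Again by \eqref{lower:differential}, the decomposition
$Q^j/Q^{j+1}=\bigoplus_{|S|=j}Q_S$ is one of differential $R$-modules. The only
subsets of $E$ stable under all translations are $\varnothing$ and $E$, so
Theorem \ref{smith}(2) gives $\tau_e(Q^j/Q^{j+1})=0$ for $0<j<q$. Therefore
$\tau_e(Q/Q^q)=0$, and the inclusion $Q^q\subseteq Q$ induces an isomorphism
\[
(R_e/\fm^qR_e)^{\oplus2}\cong\hh{\sT_e(Q^q)}
\xrightarrow{\ \cong\ }\hh{\sT_e(Q)}\,.
\]

Give $R$ the zero differential and the trivial action of $E$. The morphism
$R\to\sP_e(A)$ with $1\mapsto a^{\otimes q}$, followed by the projection to
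$Q$, is the surjection $R\to Q^q$ followed by the inclusion. By \ref{tate}(3)
and the isomorphism above, the composition
\[
\hh{\sT_e(R)}\longrightarrow\hh{\sT_e(\sP_e(A))}\longrightarrow\hh{\sT_e(Q)}
\]
is surjective. Hence the second map is surjective, and so
$\mu_e(A)\ge\tau_e(Q)=\length_R(R/\fm^q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Set $N=\rank_RF$. As $R$ is local, $D$ is finite free, so it is an object of
$\sD(R)$. The argument has four steps.

\begin{step}
\label{step:flag}
For every $Y$ in $\sD(R)$, both $\mu_e(Y\otimes F)$ and $\mu_e(Y\otimes F^*)$
are at most $N\mu_e(Y)$.
\end{step}

The subquotients of the flag are free and have zero differential, so the flag
can be refined to a filtration of $F$ whose subquotients are $N$ lines. The
annihilators of its terms form a filtration of $F^*$ of the same kind. Apply
Proposition \ref{subadditive} and \ref{mu}(3).

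\begin{step}
\label{step:upper}
$\mu_e(D)\le N^{(p-1)e}\,h_R(D)$.
\end{step}

For $e=0$ this is \ref{mu}(1). For $e\ge1$ there are inequalities
\[
\mu_e(D)\le\mu_{e-1}(D^{\otimes p})
\le\mu_{e-1}(D\otimes F^{\otimes(p-1)})
\le N^{p-1}\mu_{e-1}(D)\,.
\]
The first is \ref{mu}(4). The second is \ref{mu}(2), since $D^{\otimes p}$ is a
retract of $D\otimes F^{\otimes(p-1)}$. The third is Step \ref{step:flag},
applied $p-1$ times. The claim follows by induction.

\begin{step}
\label{step:lower}
$\length_R(R/\fm^{p^e})\le\mu_e(D\otimes D^*)$.
\end{step}

The identity map of $D$ is an even cycle in
$A=\Hom_R(D,D)\cong D\otimes D^*$. Suppose that it becomes a boundary in
$A/\fm A$. Then there is an endomorphism $\chi$ of the $R$-module $D$ such that
$u=\delta\chi+\chi\delta$ is congruent to the identity modulo $\fm$. The map $u$
commutes with $\delta$, and is bijective by Nakayama's Lemma, so $\hh u$ is
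bijective. On the other hand, $u$ sends cycles to boundaries, so $\hh u=0$.
This contradicts $\hh D\ne0$. Hence Proposition \ref{lower} applies to $A$.

\begin{step}
The inequalities in the theorem hold.
\end{step}

Since $D\otimes D^*$ is a retract of $D\otimes F^*$, the first three steps give
\[
\length_R(R/\fm^{p^e})\le\mu_e(D\otimes F^*)\le N\mu_e(D)
\le N^{(p-1)e+1}h_R(D)\,.
\]
This is \eqref{local:estimate}. The Hilbert--Samuel polynomial of $R$ has
degree $d=\dim R$, so there is a real number $c>0$ with
$\length_R(R/\fm^{p^e})\ge c\,p^{ed}$ for all $e$. Thus
\[
p^{d}\le N^{p-1}\big(Nh_R(D)/c\big)^{1/e}\quad\text{for all }e\ge1\,.
\]
As $h_R(D)$ is finite, letting $e$ tend to infinity yields $p^d\le N^{p-1}$.
\end{proof}

\section{Rank inequality. II}
\label{sec:global}

We now allow $R$ to be any commutative noetherian ring. The relative form of
the next statement, and its reduction to the local case, follow the treatment
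of the Class Inequality in \cite[\S4]{ABI}.

Throughout the section $F$ is a differential $R$-module with a finite free
flag, $D$ is a retract of $F$ with $\hh D\ne0$, and $I=\Ann_R\hh D$. Set
\[
\varepsilon=
\begin{cases}
1&\text{if $p=2$, or if $F$, its flag, and the retraction are graded;}\\
\frac12&\text{otherwise.}
\end{cases}
\]

\begin{theorem}
\label{global}
If $S$ is a commutative noetherian $R$-algebra and $\fq$ is a minimal prime of
$IS$ that contains $p$, then
\[
\rank_RF\ge\varepsilon\,p^{d/(p-1)}\quad\text{where}\quad
d=\dim(S_\fq/pS_\fq)\,.
\]
\end{theorem}

Recall that $\supheight I$ is the supremum of the heights of the proper ideals
of the form $IS$, where $S$ ranges over the commutative noetherian
$R$-algebras. It is at least $\height I$. When $pR=0$ the number $d$ in the
theorem is the height of $\fq$, so we get the following result. For $D=F$ it
contains the Exponential Rank Inequality of the introduction.

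\begin{corollary}
\label{superheight}
If $R$ has characteristic $p$ and $d=\supheight I$, then
$\rank_RF\ge\varepsilon\,p^{d/(p-1)}$. In particular,
\cite[Conjecture 5.3]{ABI} holds for every local ring of characteristic $2$.
\qed
\end{corollary}

Under the same hypotheses, \cite[Theorem 5.1]{ABI} gives $\rank_RF\ge2d$.

Factoring out $p$ lowers the dimension of a local ring by at most one, so the
case $S=R$ of the theorem also covers mixed characteristic.

\begin{corollary}
\label{mixed}
If $R$ is local with residue field of characteristic $p$, and $\hh D$ has
finite length, then $\rank_RF\ge\varepsilon\,p^{(\dim R-1)/(p-1)}$.
\qed
\end{corollary}

\begin{remark}
Iyengar and Walker \cite[\S4]{IW} ask for a real number $a>1$ such that every
finite free complex with non-zero homology of finite length over a regular
local ring $R$ has total rank at least $a^{\dim R}$. By Corollary
\ref{superheight}, $a=p^{1/(p-1)}$ works for all local rings of characteristic
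$p$. The number $a=p^{1/(2p-2)}$ works for all local rings of residual
characteristic $p$. This follows from Corollary \ref{mixed} when $\dim R\ge2$;
when $\dim R=1$ the rank is at least $2$, and $2\ge a$.
\end{remark}

\begin{remark}
For $p=2$, Koszul complexes on systems of parameters show that Corollary
\ref{superheight} is sharp over every local ring. The flag cannot be dispensed
with: \cite[Example 5.6]{ABI} is a free differential module of rank $2$ with
$d=2$. For odd $p$ we do not know the best base. It is less than $2$, since
\cite[\S4]{IW} provides complexes of rank $252$ with $d=8$. When $d$ is small
compared with $p$, the linear bound $2d$ remains the stronger one.
\end{remark}

We need one result from \cite{ABI}.

\begin{chunk}\textit{Base change.}
\label{basechange}
For $D$ and $I$ as above, and for every commutative noetherian $R$-algebra
$S'$, \cite[Theorem 4.4]{ABI} gives
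\[
\Supp_{S'}\hh{S'\otimes_RD}=\Supp_{S'}(S'/IS')\,.
\]
\end{chunk}

\begin{proof}[Proof of Theorem \ref{global}]
The ring $S'=S_\fq/pS_\fq$ is local, of characteristic $p$ and dimension $d$,
and $IS'$ is primary to its maximal ideal. Set $F'=S'\otimes_RF$ and
$D'=S'\otimes_RD$. Then $F'$ has a finite free flag and the same rank as $F$,
and $D'$ is a retract of $F'$; these data are graded if the original ones are.
The module $\hh{D'}$ is finitely generated, so by \ref{basechange} it has
non-zero finite length.

If $\varepsilon=1$, apply Theorem \ref{local} to $F'$ and $D'$. Otherwise,
apply it to the graded differential modules $\widetilde{F'}$ and
$\widetilde{D'}$ of \ref{gradings}, to get $(2\rank_RF)^{p-1}\ge p^d$.
\end{proof}

\section{Group algebras}
\label{sec:groups}

In this section $k$ is a field of characteristic $p$, and we use Section
\ref{sec:powers} with $R=k$. For a complex $C$ of $k$-vector spaces set
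$h(C)=\sum_n\rank_k\HH nC$. The first result is the Homology Inequality of the
introduction.

\begin{theorem}
\label{group}
Let $G$ be a finite group containing $(\BZ/p)^r$. If $C$ is a bounded complex
of projective $kG$-modules with $\hh C\ne0$, then $h(C)^{p-1}\ge p^r$.
\end{theorem}

\begin{corollary}
\label{actions}
Let $G=(\BZ/p)^r$ and let $X$ be a non-empty finite-dimensional $G$-CW complex.
If $s$ is the largest rank of an isotropy group, then
\[
\sum_n\rank_{\BF_p}\HH n{X;\BF_p}\ge p^{(r-s)/(p-1)}\,.
\]
\end{corollary}

\begin{remark}
The algebraic form of Carlsson's conjecture \cite{Ca} predicts $h(C)\ge2^r$. It
holds for $p=2$ by \cite{Va}, which also treats actions that are not free. It
fails for odd $p$ and $r\ge8$ by \cite{IW}. For odd $p$ the linear bound
$h(C)\ge r+1$ follows from the estimate for Loewy lengths in \cite{ABIM}. The
case $s=0$ of the corollary, for finite simplicial sets, is the result of
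VandeBogert and Walker announced in \cite[\S1]{Va}.
\end{remark}

We regard bounded complexes of finitely generated $kG$-modules as objects of
$\sD(k,G)$, by taking the direct sum of their terms. The next lemma takes the
place of Step \ref{step:flag} in the proof of Theorem \ref{local}.

\begin{lemma}
\label{group:flag}
Let $G$ be a finite $p$-group, and let $C$ and $X$ be bounded complexes of
finitely generated $kG$-modules. If the terms of $C$ are free, then
\[
\mu_e(C\otimes_kX)\le h(X)\,\mu_e(C)\,.
\]
\end{lemma}

\begin{proof}
Write $Z_n$ and $B_n$ for the cycles and the boundaries in $X_n$. The
subcomplexes $\cdots\to X_{n+1}\to Z_n\to0$ filter $X$, with subquotients
$X_{n+1}/Z_{n+1}\to Z_n$. Such a subquotient contains the acyclic subcomplex
$X_{n+1}/Z_{n+1}\to B_n$, with quotient $\HH nX$. The only simple $kG$-module is
$k$. Hence $X$ has a finite filtration in which $h(X)$ subquotients are lines
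and the others are acyclic.

By Proposition \ref{subadditive} and \ref{mu}(3), it remains to show
$\mu_e(C\otimes_kY)=0$ for each acyclic subquotient $Y$. The bounded complex
$\sP_e(C\otimes_kY)$ consists of projective $kG$-modules and is acyclic by the
K\"unneth formula, so it is contractible over $kG$. Thus
$\sP_e(C\otimes_kY)_G$ is acyclic, and Theorem \ref{smith}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
By restriction we may assume $G=(\BZ/p)^r$, so that $kG$ is a commutative
local ring. We may also assume that $N=h(C)$ is finite. Replacing $C$ with its
minimal free resolution, we arrange that it is a bounded complex of finite free
modules.

From \ref{mu}(4) and Lemma \ref{group:flag}, with $X=C^{\otimes(p-1)}$, we get
$\mu_e(C)\le N^{p-1}\mu_{e-1}(C)$. Therefore
\[
\mu_e(C)\le N^{(p-1)e}\,h(C_G)\,.
\]

Next we compute $\mu_e(kG)$. The module $\sP_e(kG)_G$ has zero differential,
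and it has a basis permuted by $E_e$: the set $\Omega$ of functions
$E_e\to G$ modulo multiplication by constants. Each class contains exactly one
function $f$ with $f(1)=1$. The class is fixed by $E_e$ if and only if for each
$\sigma\in E_e$ there is a $g_\sigma\in G$ with $f(\sigma x)=g_\sigma f(x)$ for
all $x\in E_e$. Taking $x=1$ gives $g_\sigma=f(\sigma)$, so this says that $f$
is a homomorphism. Theorem \ref{smith}(2) and \ref{tate}(3) yield
\[
\mu_e(kG)=|\Hom(E_e,G)|=p^{er}\,.
\]

Let $C'$ be the complex $C$ with trivial action of $G$. The map
$c\otimes g\mapsto gc\otimes g$ is an isomorphism
$C'\otimes_kkG\cong C\otimes_kkG$. Since $\hh C\ne0$, some line $L$ is a
retract of $C'$, and so $kG\otimes_kL$ is a retract of $C\otimes_kkG$. Now
\ref{mu}(2), \ref{mu}(3), and Lemma \ref{group:flag} give
\[
p^{er}=\mu_e(kG)\le\mu_e(C\otimes_kkG)\le p^r\mu_e(C)
\le p^rN^{(p-1)e}\,h(C_G)\,.
\]
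The number $h(C_G)$ is finite. Take $e$th roots and let $e$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{actions}]
We restrict to a shifted subgroup, as in \cite{Cn}. Take $k$ infinite and let
$\fn$ be the maximal ideal of $kG$. For each subgroup $H$ of rank $s$, the
surjection $kG\to k[G/H]$ induces a surjection of cotangent spaces, whose
kernel is an $s$-dimensional subspace of the $r$-dimensional space $\fn/\fn^2$.
Choose $u_1,\dots,u_{r-s}\in\fn$ whose classes span a common complement to
these finitely many subspaces. As $u_i^p=0$, they define a homomorphism
\[
\Lambda=k[y_1,\dots,y_{r-s}]/(y_1^p,\dots,y_{r-s}^p)\longrightarrow kG\,.
\]
For each $H$ of rank $s$ the composition $\Lambda\to k[G/H]$ is surjective on
cotangent spaces, hence surjective, hence bijective by a count of dimensions.

Every isotropy group $H'$ lies in some subgroup $H$ of rank $s$. The module
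$k[G/H']=kG\otimes_{kH}k[H/H']$ has a filtration with subquotients $k[G/H]$, so
it is free over $\Lambda$. The cellular chain complex of $X$ with coefficients
in $k$ is thus a bounded complex of free $\Lambda$-modules with non-zero
homology. Since $\Lambda$ is isomorphic to the group algebra of
$(\BZ/p)^{r-s}$, Theorem \ref{group} applies.
\end{proof}

\section{Square-zero matrices}
\label{sec:matrices}

Because Theorem \ref{global} puts no condition on the singularities of the
ring, it can be read as a height theorem for determinantal ideals. For the
ideals below, the Rank Inequality of \cite{ABI} gives the bound $r$.

\begin{theorem}
Let $R$ be a commutative noetherian ring of characteristic $p$, and let $A$ be
a strictly upper triangular $2r\times2r$ matrix over $R$ with $A^2=0$. Every
prime ideal $\fq$ minimal over the ideal of $r\times r$ minors of $A$ satisfies
\[
\height\fq\le
\begin{cases}
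1+\log_2r&\text{when $p=2$;}\\
(p-1)\log_p(4r)&\text{when $p$ is odd.}
\end{cases}
\]
\end{theorem}

\begin{proof}
The matrix $A$ makes $F=R^{2r}$ a differential module with a finite free flag.
Let $\fp$ be a prime ideal of $R$, with residue field $\kappa$. By
\ref{basechange}, $\fp$ contains $\Ann_R\hh F$ if and only if
$\hh{\kappa\otimes_RF}\ne0$. The latter holds if and only if $A$ has rank less
than $r$ over $\kappa$, that is, if and only if $\fp$ contains the $r\times r$
minors of $A$. Hence $\fq$ is minimal over $\Ann_R\hh F$. Theorem \ref{global},
with $S=R$ and $D=F$, gives $2r\ge\varepsilon\,p^{(\height\fq)/(p-1)}$, and the
assertion follows on taking logarithms.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
Y.~Andr\'e,
\textit{La conjecture du facteur direct},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 71--93.

\bibitem{ABI}
L.~L.~Avramov, R.-O.~Buchweitz, S.~Iyengar,
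\textit{Class and rank of differential modules},
Invent. Math. \textbf{169} (2007), 1--35; \texttt{arXiv:math/0602344}.

\bibitem{ABIM}
L.~L.~Avramov, R.-O.~Buchweitz, S.~B.~Iyengar, C.~Miller,
\textit{Homology of perfect complexes},
Adv. Math. \textbf{223} (2010), 1731--1781.

\bibitem{BCR}
D.~J.~Benson, J.~F.~Carlson, J.~Rickard,
\textit{Complexity and varieties for infinitely generated modules, II},
Math. Proc. Cambridge Philos. Soc. \textbf{120} (1996), 597--615.

\bibitem{Cn}
J.~F.~Carlson,
\textit{The varieties and the cohomology ring of a module},
J. Algebra \textbf{85} (1983), 104--143.

\bibitem{Ca}
G.~Carlsson,
\textit{Free $(\BZ/2)^k$-actions and a problem in commutative algebra},
Transformation Groups (Pozna\'n, 1985),
Lecture Notes in Math. \textbf{1217}, Springer, Berlin, 1986; 79--83.

\bibitem{Da}
E.~C.~Dade,
\textit{Endo-permutation modules over $p$-groups, II},
Ann. of Math. (2) \textbf{108} (1978), 317--346.

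\bibitem{Fl}
E.~E.~Floyd,
\textit{On periodic maps and the Euler characteristics of associated spaces},
Trans. Amer. Math. Soc. \textbf{72} (1952), 138--147.

\bibitem{IW}
S.~B.~Iyengar, M.~E.~Walker,
\textit{Examples of finite free complexes of small rank and small homology},
Acta Math. \textbf{221} (2018), 143--158.

\bibitem{NS}
T.~Nikolaus, P.~Scholze,
\textit{On topological cyclic homology},
Acta Math. \textbf{221} (2018), 203--409.

\bibitem{Va}
K.~VandeBogert,
\textit{Carlsson's conjecture and the generalized total rank conjecture in
characteristic two},
preprint (2026), \texttt{arXiv:2607.22844}.

\bibitem{VW}
K.~VandeBogert, M.~E.~Walker,
\textit{The total rank conjecture in characteristic two},
\texttt{arXiv:2305.09771}.

\bibitem{Wa}
M.~E.~Walker,
\textit{Total Betti numbers of modules of finite projective dimension},
Ann. of Math. (2) \textbf{186} (2017), 641--646.

\end{thebibliography}
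\end{document}
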